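\documentclass[12pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cA}{\mathcal A}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cB}{\mathcal B}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\gc}{\gamma_{\mathrm{conj}}}
\newcommand{\gw}{\gamma_{\mathrm{Weyl}}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\bb}{\mathbf b}
\newcommand{\bu}{\mathbf u}
\newcommand{\bv}{\mathbf v}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

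\title{Sharp spectral gap and fractal Weyl law for Ruelle resonances of typical open partially expanding maps}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the Ruelle resonances of a circle extension of an iterated function scheme when the frequency $\nu$ in the neutral direction tends to infinity. Arnoldi, Faure and Weich gave upper bounds for their modulus and for their number. We determine both for almost every smooth roof function. The logarithm of the spectral radius converges to $\frac12\Pr(2(\mathrm{Re}\,V-J))$, the value conjectured by Faure and Weich. For $\gamma$ below this value there are $\nu^{d(\gamma)+o(1)}$ resonances of modulus at least $e^\gamma$, where $d(\gamma)$ is given by a variational formula. Below an explicit threshold $d(\gamma)$ is the dimension $\delta$ of the trapped set, so the fractal Weyl exponent is attained. We also prove the upper bound $O(\nu^\delta)$ for every roof function, and show by an example that minimal captivity does not imply the formula for the spectral radius.
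\end{abstract}

\tableofcontents

\section{Introduction}

An ``open partially expanding map'' in the sense of Arnoldi, Faure and Weich \cite{AFW} expands a Cantor set $K$ of the line and rotates a circle by an angle $\tau(x)$, the ``roof function''. Its transfer operator splits into operators $\hat F_\nu$, one for each frequency $\nu$ along the circle, and each of them has a discrete spectrum of Ruelle resonances. Two questions arise as $\nu\to\infty$: how large are the resonances, and how many are there? Under a hypothesis called ``minimal captivity'', \cite{AFW} answers both by upper bounds, an asymptotic spectral gap and a fractal Weyl bound $O(\nu^{\delta+\eta})$ for every $\eta>0$, where $\delta=\dim_HK$. The purpose of this paper is to replace these upper bounds by equalities, for almost every smooth roof function.

Section \ref{s:model} describes the model and the meaning of ``almost every''. The results are in Section \ref{s:main}. Theorem \ref{t:every} removes the loss $\eta$ and the captivity hypothesis from the Weyl bound. Theorem \ref{t:gap} gives the limit of the spectral radius. Theorem \ref{t:weyl}, the main result, gives the growth exponent of the number of resonances outside every smaller disc. In Section \ref{s:example} we exhibit a minimally captive system for which the formula for the spectral radius fails.

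The proofs occupy Sections \ref{s:every} to \ref{s:lower}. They use times much longer than $\log\nu$, for which losses polynomial in $\nu$ are harmless. The upper bounds come from a second moment estimate. The lower bounds need two further steps, because $\hat F_\nu$ is far from normal. We first show that the resolvent of a random operator is rarely very large, so that large singular values of a high power must come from resonances. We then produce such singular values by isolating subsystems on which a fourth moment can be computed.

The best general bound for the spectral radius in this model is due to Faure and Weich \cite{FW}. It is recalled in Remark \ref{r:compare}, and \cite{FW} also states the conjecture proved here. Tsujii \cite{Ts} obtained bounds for generic expanding semiflows. Gaussian roof functions were used by Naud \cite{Na19}, who proved with positive probability a lower bound of half-pressure type for the mixing rate of circle extensions of Anosov maps, and by Gossart \cite{Go}, who found the limit law of flat traces up to an Ehrenfest time. Our second moment estimate is a version of their averaging.

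Fractal Weyl upper bounds go back to Sj\"ostrand \cite{Sj}, and to Guillop\'e, Lin and Zworski \cite{GLZ} for Schottky groups. Their sharpness was conjectured in \cite{LSZ}. As far as we know, it had been proved only for exactly solvable models such as the Walsh baker's map \cite{NZ}. For Schottky surfaces, Jakobson and Naud \cite{JN} conjectured an essential gap at $\mathrm{Re}\,s=\delta/2$, and improved upper bounds to the right of this line are given in \cite{Na14,Dy,Cu,So}. Upper bounds of large deviation type for damped waves are due to Anantharaman \cite{An}. Naud \cite{Na26} has obtained a Weyl law for the singular values of transfer operators twisted by large random permutations. The idea that tiny random perturbations force a Weyl law for a non self-adjoint operator comes from the work of Hager and Sj\"ostrand \cite{HS}.

\section{The transfer operator}\label{s:model}

\subsection{Iterated function scheme}

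\begin{defn}
\textbf{``Iterated function scheme''} \cite{AFW}. Let $I_1,\dots,I_N$, $N\ge2$, be disjoint compact intervals with union $I$. Let $A\in\{0,1\}^{N\times N}$ be primitive, and write $i\rightsquigarrow j$ when $A_{i,j}=1$. For $i\rightsquigarrow j$ we are given smooth maps $\phi_{i,j}:I_i\to\mathrm{Int}(I_j)$ with pairwise disjoint images and $0<|\phi_{i,j}'|\le\theta<1$.
\end{defn}

After an affine change of variable, $I\subset(-\pi,\pi)$, and we regard $I$ as a subset of $\T=\mathbb R/2\pi\mathbb Z$. The multivalued map $\phi=(\phi_{i,j})$ has an expanding inverse $\phi^{-1}:\phi(I)\to I$. We put $J=\log|(\phi^{-1})'|>0$.

A \textbf{word} of length $|u|=n\ge1$ is a sequence $u=(u_0,\dots,u_n)$ with $u_{j-1}\rightsquigarrow u_j$. We put $\phi_u=\phi_{u_{n-1},u_n}\circ\dots\circ\phi_{u_0,u_1}$. The \textbf{cell} of $u$ is $I_u=\phi_u(I_{u_0})$, and $\rho_u$ is its diameter. If $u_n=v_0$, the concatenation $uv$ has length $|u|+|v|$, and $I_{uv}\subset I_v$. The Birkhoff sum of a function $\varphi$ is $\varphi_u=\sum_{j=1}^n\varphi\circ\phi_{(u_0,\dots,u_j)}$. Bounded distortion \cite{Fa} gives, uniformly in the words and for $j\ge1$,
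\begin{gather}
|\phi_u'|\asymp\rho_u,\qquad|\phi_u^{(j)}|\le C_j\rho_u,\qquad\rho_{uv}\asymp\rho_u\rho_v,\qquad C^{-|u|}\le\rho_u\le C\theta^{|u|},\label{e:dist}\\
|\varphi_u^{(j)}|\le C_j\|\varphi\|_{C^j},\qquad\mathrm{dist}(I_u,I_{u'})\ge C^{-1}\rho_u\quad\text{if }u\ne u',\ |u|=|u'|.\label{e:gap}
\end{gather}

\subsection{The trapped set and the topological pressure}

The trapped set $K=\bigcap_n\phi^n(I)$ is a Cantor set of dimension $\delta\in(0,1)$. Its $r$-neighborhood has Lebesgue measure $O(r^{1-\delta})$ \cite{Fa}. Below, $\mu$ ranges over the $\phi^{-1}$-invariant probability measures on $K$. We write $h(\mu)$ for the entropy, $\mu(\varphi)=\int\varphi\,d\mu$, and
\[
\dim\mu:=h(\mu)/\mu(J),\qquad\Pr(\varphi):=\max_\mu\big(h(\mu)+\mu(\varphi)\big).
\]
We use the following standard facts \cite{Bo,Fa}. The entropy is affine and upper semicontinuous. For smooth $\varphi$ the maximum is attained at a unique equilibrium state, which has positive entropy. If $\Pr(\varphi)<0$, then $\sum_u\sup e^{\varphi_u}<\infty$, the sum being over all words. Finally $\Pr(-\delta J)=0$, so $\dim\mu\le\delta$, with equality only for the equilibrium state $\mu_\delta$ of $-\delta J$.

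\subsection{Ruelle resonances}

Let $\tau\in C^\infty(\T;\mathbb R)$ be the roof function and $V\in C^\infty(I;\mathbb C)$ the potential. Fix $\chi\in C_0^\infty(\mathrm{Int}(I);[0,1])$ equal to $1$ near $\phi(I)$. The transfer operator is
\[
\hat F_\nu\varphi=e^{V+i\nu\tau}\,(\chi\varphi)\circ\phi^{-1}\quad\text{on }\phi(I),\qquad\hat F_\nu\varphi=0\quad\text{elsewhere}.
\]
Our $\nu$ is $1/\hbar$ in \cite{AFW}. The Fourier modes of the map $(x,y)\mapsto(\phi^{-1}(x),y+\tau(x))$, $y\in\mathbb R/\mathbb Z$, correspond to $\nu\in2\pi\mathbb Z$.

By the theorem on discrete spectrum in \cite{AFW}, $\hat F_\nu$ has essential spectral radius $O(\theta^m)$ on the Sobolev space $H^{-m}$. Its eigenvalues outside that radius depend neither on $m$ nor on $\chi$, and the generalized eigendistributions are supported in $K$. These eigenvalues are the \textbf{Ruelle resonances}. We denote by $r_s(\nu)$ their largest modulus ($0$ if there are none) and, counting with algebraic multiplicity, we put
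\[
\cN(\nu,\gamma):=\sharp\{\text{resonances }\lambda\text{ of }\hat F_\nu\text{ with }|\lambda|\ge e^\gamma\}.
\]

We work with the transposed operator $\cL$ on $H^m(\T)$, which has the same resonances. Let $g_u=\exp\big((V-J+i\nu\tau)_u\big)$. Then
\[
\cL^n=\sum_{|u|=n}\cL_u,\qquad\cL_uf=1_{I_{u_0}}\,\chi\,g_u\cdot f\circ\phi_u .
\]
The product $\cL_u\cL_v$ is $\cL_{uv}$ if $uv$ is defined, and $0$ otherwise. We put
\[
W:=\mathrm{Re}\,V-J,\qquad a_u:=\sup e^{W_u}.
\]
Then $|g_u|\asymp a_u$ and $a_{uv}\asymp a_ua_v$. Note that $a_u$ depends neither on $\tau$ nor on $\nu$.

\subsection{Random roof functions}

Let $(e_j)_{j\ge0}$ be the basis $1,\cos x,\sin x,\cos2x,\dots$ Fix a sequence $(\sigma_j)$ which decays faster than any power of $j$ and satisfies, for some $c>0$,
\begin{equation}\label{e:sigma}
\sigma_j\ge c\exp\big(-(\log(j+1))^{11/10}\big).
\end{equation}

\begin{defn}\label{d:random}
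Let $\tau_0\in C^\infty(\T;\mathbb R)$ be arbitrary. The \textbf{random roof function} is $\tau=\tau_0+\sum_j\sigma_jX_je_j$, where the $X_j$ are independent standard Gaussian variables.
\end{defn}

Almost surely $\tau$ is smooth. The perturbation may be as small as we like, and it does not depend on $\nu$. Since $\tau_0$ is arbitrary, a property which holds almost surely holds on a dense set of roof functions, which is prevalent in the sense of \cite{HSY}.

\section{Main results}\label{s:main}

\subsection{An upper bound for every roof function}

\begin{thm}\label{t:every}
\textbf{``Fractal Weyl upper bound''.} For every smooth $\tau$ and every $\gamma\in\mathbb R$ we have $\cN(\nu,\gamma)=O(\nu^\delta)$ as $\nu\to\infty$.
\end{thm}

The bound of \cite{AFW} is $O(\nu^{\delta+\eta})$, and it assumes minimal captivity and a symmetric matrix $A$. Theorem \ref{t:every} is the smooth analogue of the bound of \cite{GLZ}.

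\subsection{Asymptotic spectral gap and fractal Weyl law}

Define
\[
\gamma(\mu):=\tfrac12h(\mu)+\mu(W),\qquad\gc:=\max_\mu\gamma(\mu)=\tfrac12\Pr(2W),\qquad\gw:=\gamma(\mu_\delta),
\]
and, for $\gamma\le\gc$,
\begin{equation}\label{e:d}
d(\gamma):=\max\{\dim\mu\ :\ \gamma(\mu)\ge\gamma\}.
\end{equation}
The function $d$ is positive and nonincreasing, and $d(\gamma)=\delta$ if and only if $\gamma\le\gw$. It is also continuous. Continuity from the left follows from the upper semicontinuity of entropy. For continuity from the right, mix a maximizer in \eqref{e:d} with a small amount of the equilibrium state of $2W$.

\begin{thm}\label{t:gap}
\textbf{``Exact asymptotic spectral gap''.} For the random roof function of Definition \ref{d:random}, almost surely
\[
\limsup_{\nu\to\infty,\ \nu\in\mathbb R}\log r_s(\nu)=\lim_{\nu\to\infty,\ \nu\in2\pi\mathbb N}\log r_s(\nu)=\tfrac12\Pr\big(2(\mathrm{Re}\,V-J)\big).
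\]
\end{thm}

\begin{thm}\label{t:weyl}
\textbf{``Fractal Weyl law''.} For the random roof function of Definition \ref{d:random}, almost surely, for every $\gamma<\gc$,
\[
\lim_{\nu\to\infty,\ \nu\in2\pi\mathbb N}\frac{\log\cN(\nu,\gamma)}{\log\nu}=d(\gamma).
\]
In particular $\cN(\nu,\gamma)=\nu^{\delta+o(1)}$ for every $\gamma<\gw$.
\end{thm}

\begin{rem}\label{r:compare}
Under minimal captivity, \cite{AFW} bounds $\limsup\log r_s(\nu)$ by $\gamma_+=\max_\mu\mu(W+J/2)$. This is strictly larger than $\gc$, because $h(\mu)\le\delta\mu(J)$. Under the same hypothesis and in a range of parameters, \cite{FW} gives the bound $\gc+\frac14\langle J\rangle$, where $\langle J\rangle>0$ is an averaged expansion rate. Theorem \ref{t:gap} proves the conjecture of \cite{FW} that the generic value is $\gc$, with ``generic'' understood in the measure theoretic sense.
\end{rem}

\begin{rem}
Take $V=(1-a)J$, the potential which corresponds to $\mathrm{Re}\,s=a$ for a Schottky surface. Then $\gamma(\mu)=\mu(J)(\frac12\dim\mu-a)$. So almost surely there are $\nu^{\delta+o(1)}$ resonances of modulus at least $1$ if $a<\delta/2$, and none for large $\nu$ if $a>\delta/2$. This is the picture predicted by \cite{LSZ,JN}.
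\end{rem}

\begin{rem}
For $\gamma>\gc$ and $m$ large, Proposition \ref{p:upper} gives almost surely $\|\hat F_\nu^n\|_{H^{-m}}\le|\nu|^Ce^{\gamma n}$ for all $n$ and all large $|\nu|$ (negative $\nu$ amounts to replacing $\tau_0$ by $-\tau_0$). Fourier components of smooth observables decay rapidly. Hence the expansion of correlation functions in \cite{AFW} holds with $\gc$ in place of $\gamma_+$.
\end{rem}

\begin{rem}
Let us state what is not proved. We obtain the exponent, but not a lower bound $c\nu^\delta$. The lower bounds hold along $2\pi\mathbb N$, or along any fixed sequence with $\sum\nu_j^{-2}<\infty$, but we do not prove them for all large real $\nu$. Theorems \ref{t:gap} and \ref{t:weyl} say nothing about a prescribed roof function, such as that of a Schottky surface.
\end{rem}

\section{A minimally captive example with a larger spectral radius}\label{s:example}

The canonical map of \cite{AFW} has the branches $(x,\xi)\mapsto(x',\xi/\phi_{i,j}'(x)+\tau'(x'))$, where $x'=\phi_{i,j}(x)$. Minimal captivity means that, for a small neighborhood of its trapped set, each point of the neighborhood has at most one image in it. One could hope that this suffices for Theorem \ref{t:gap}. It does not, as the following example shows. It is modeled on the open baker's maps with small alphabets of \cite{DJ}.

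Take the letters $j\in\{0,1\}$, all transitions allowed, and
\[
\phi_{i,j}(x)=\frac{x+j}{100},\qquad I_j=\Big[\frac{j-1/4}{100},\frac{j+1/4}{100}\Big],\qquad V=0,\qquad\tau(x)=jx\ \text{ on }I_j.
\]

\begin{prop}
This system is minimally captive and $e^{\gc}=\sqrt2/100$, but $r_s(\nu)\ge1.8/100$ for $\nu=2\pi\cdot100^k$ and every $k\ge1$.
\end{prop}

\begin{proof}
The canonical map sends $\xi$ to $100\xi+j$. The trapped set lies in $|\xi|\le1/99$, and the two images of a point have momenta differing by $1$. This gives minimal captivity. The value of $\gc$ is immediate.

The orbit of $0$ along $(w_1,\dots,w_n)$ is $x_t=\sum_{s\le t}w_s100^{s-t-1}$. Reducing $\nu w_tx_t$ modulo $2\pi$, we get $(\cL^n1)(0)=100^{-n}Z$ with
\[
Z=\sum_{w\in\{0,1\}^n}\exp\Big(i\sum_s\alpha_sw_s+i\sum_{s<t}\beta_{st}w_sw_t\Big).
\]
Here $\alpha_s=0$, and $\beta_{st}=\beta_{ts}$ equals $2\pi\cdot100^{k-1-|t-s|}$ if $|t-s|\ge k$ and $0$ otherwise. So
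\begin{equation}\label{e:ising}
|\alpha_s|+\sum_{t\ne s}|\beta_{st}|\le\epsilon:=4\pi/99\qquad\text{for all }s.
\end{equation}
Let $Z_{s,0}$ and $Z_{s,1}$ be the parts of $Z$ with $w_s=0$ and $w_s=1$. For all real coefficients satisfying \eqref{e:ising}, we claim that $|Z|\ge1.8^n$ and that $Z_{s,1}=e^{\kappa}Z_{s,0}$ with $|\kappa|\le\epsilon$. The induction on $n$ is a familiar one \cite{Ba}. The sums $Z_{s,0}$ and $e^{-i\alpha_s}Z_{s,1}$ are the values at $y=0$ and $y=1$ of the sum $Z(y)$ over $n-1$ sites with fields $\alpha_t+y\beta_{st}$. This sum satisfies \eqref{e:ising}. By induction $|Z(y)_{t,1}/Z(y)|\le1$, hence $|\partial_y\log Z(y)|\le\sum_t|\beta_{st}|$. So $|\kappa|\le\epsilon$, and $|Z|\ge(3-e^\epsilon)|Z_{s,0}|\ge1.8^n$.

Thus $\cL$ has spectral radius at least $1.8/100$ on every $H^m$. For large $m$ this radius is attained by a resonance.
\end{proof}

\section{Proof of Theorem \ref{t:every} about the upper bound for every roof function}\label{s:every}

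From now on $m\ge2$ is an integer and $\nu$ is large. We use the Hilbert norm
\[
\|f\|_m^2=\|f\|_{L^2}^2+\nu^{-2m}\|f^{(m)}\|_{L^2}^2 .
\]
It satisfies $\nu^{-j}\|f^{(j)}\|_{L^2}\le\|f\|_m$ for $j\le m$, and $\|f\|_\infty\le C\nu^{1/2}\|f\|_m$. Operator norms and singular values $s_j$ refer to this norm, $s_j$ being the distance to the operators of rank less than $j$.

We assume $\|\tau\|_{C^{m+1}}\le B$. Constants $C$ and $c>0$ may depend on $m$, $B$ and other fixed parameters, but not on $\nu$ or on the words. The constants $C_0,C_1,C_2$ depend neither on $m$ nor on $B$.

\begin{lem}\label{l:LY}
Let $0\le\chi_1\le1$ satisfy $|\chi_1^{(j)}|\le C\nu^j$ for $j\le m$, and let $\chi_1$ be supported in a set $U$ with $\phi(U\cap I)\subset U$. Then
\[
\|\chi_1\cL f\|_m\le C_0\theta^m\|f\|_m+C\sum_{j<m}\nu^{-j}\|f^{(j)}\|_{L^2(U)}.
\]
This also holds for complex $\tau$ with $|\mathrm{Im}\,\tau|\le1/\nu$. In particular $\|\cL\|\le C$. If $\Pi$ is the Fourier projector on the frequencies of modulus at most $\nu^2$, then $\|\cL(1-\Pi)\|\le2C_0\theta^m$.
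\end{lem}

\begin{proof}
Differentiate $\chi_1\cL_uf$, $|u|=1$, $m$ times. The only term containing $f^{(m)}$ is $\chi_1\chi g_u(\phi_u')^mf^{(m)}\circ\phi_u$. In the other terms $f^{(j)}\circ\phi_u$ has a coefficient $O(\nu^{m-j})$. This proves the inequality. Now take $\chi_1=1$, and note that $\nu^{-j}\|f^{(j)}\|_{L^2}\le\nu^{-1}\|f\|_m$ if $\Pi f=0$ and $j<m$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:every}]
Let $U$ be the $2/\nu$-neighborhood of $K$. Choose $\chi_1$ as in Lemma \ref{l:LY}, equal to $1$ near $K$. The generalized eigendistributions of $\hat F_\nu$ are supported in $K$. So every resonance is an eigenvalue, with at least the same multiplicity, of $\hat F_\nu\chi_1$, which is the transpose of $\chi_1\cL$.

Choose $m$ with $C_0\theta^m\le e^\gamma/4$. Cut $U$ into $O(\nu^\delta/\epsilon)$ intervals of length at most $\epsilon/\nu$. Suppose that $f,\dots,f^{(m-1)}$ vanish at the left end of each of them. Then Poincar\'e's inequality gives $\nu^{-j}\|f^{(j)}\|_{L^2(U)}\le\epsilon\|f\|_m$ for $j<m$. For a small fixed $\epsilon$ we obtain $s_{j_0+1}(\chi_1\cL)\le e^\gamma/2$ with $j_0=O(\nu^\delta)$. Since $\|\chi_1\cL\|\le C$, Lemma \ref{l:weyl} concludes the proof.
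\end{proof}

We shall also need to approximate a single branch by an operator of finite rank. Fix $m$ distinct points in each $K\cap I_i$. Let $\mathcal P_uf$ be the polynomial of degree less than $m$ which agrees with $f$ at the images under $\phi_u$ of the points chosen in $I_{u_0}$.

\begin{lem}\label{l:branch}
Put $\cA_u=\cL_u\mathcal P_u$ and $\cR_u=\cL_u-\cA_u$. Then $\cA_u$ has rank at most $m$, and
\[
\|\cA_uf\|_m\le Ca_u\sup_K|f|,\qquad\|\cA_u\|_{\HS}\le C\nu^{1/2}a_u,\qquad\|\cR_u\|\le C\nu^{1/2}a_u(\nu\rho_u)^{m-1/2}.
\]
\end{lem}

\begin{proof}
Let $\iota:[0,1]\to I_u$ be an affine bijection. By \eqref{e:dist}, the map $\iota^{-1}\circ\phi_u$ is bounded in $C^m$ and its derivative is bounded below, uniformly in $u$. So the rescaled interpolation nodes are uniformly separated. The nodes belong to $K$, hence $\|(\mathcal P_uf)\circ\iota\|_{C^m}\le C\sup_K|f|$. Moreover
\[
\|(f-\mathcal P_uf)\circ\iota\|_{H^m(0,1)}\le C\|(f\circ\iota)^{(m)}\|_{L^2}\le C\rho_u^{m-1/2}\nu^m\|f\|_m.
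\]
It remains to compose with $\iota^{-1}\circ\phi_u$ and to use $|g_u^{(j)}|\le C\nu^ja_u$, which follows from \eqref{e:gap}.
\end{proof}

\section{Gaussian perturbations adapted to the cells}\label{s:gauss}

Throughout, we write
\[
\Lambda=\log\nu,\qquad\varsigma=\exp(-\Lambda^{9/10}).
\]
We say that a statement holds \textbf{with high probability} if, for each $B$, the probability that it fails while $\|\tau\|_{C^{m+1}}\le B$ is $O(\nu^{-2})$. By the Borel--Cantelli lemma it then holds almost surely for all large $\nu$ in a given arithmetic progression.

For $\psi=\sum_j\hat\psi_je_j$ put $\|\psi\|_*^2=\sum_j\hat\psi_j^2/\sigma_j^2$. Then $\|\psi\|_{C^{m+1}}\le C\|\psi\|_*$. Call a family of real functions $\psi_1,\dots,\psi_D$ \textbf{admissible} if $D\le\nu$ and $\sum_l\|\psi_l\|_*\le\Lambda^{-2}$. Given such a family and a deterministic function $\tilde\tau$, we write
\[
\tau_\xi=\tilde\tau+\sum_l\xi_l\psi_l,
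\]
where the $\xi_l$ are independent standard Gaussian variables. If $\max|\xi_l|\le\Lambda$, then $\|\tau_\xi-\tilde\tau\|_{C^{m+1}}\le1$.

\begin{lem}\label{l:split}
For an admissible family and a Borel set $\mathcal E$ of roof functions,
\[
\PP\big(\tau\in\mathcal E,\ \|\tau\|_{C^{m+1}}\le B\big)\le\sup_{\|\tilde\tau\|_{C^{m+1}}\le B+1}\PP\big(\tau_\xi\in\mathcal E,\ \max|\xi_l|\le\Lambda\big)+2\nu e^{-\Lambda^2/2}.
\]
\end{lem}

\begin{proof}
Let $v_l\in\ell^2$ be the sequence of coefficients of $\psi_l$ divided by the $\sigma_j$. The finite rank operator $S=\sum_lv_l\otimes v_l$ satisfies $0\le S\le1$. So $X=(X_j)$ has the same law as $(1-S)^{1/2}X+\sum_l\xi_lv_l$, with $\xi$ independent of $X$. Thus $\tau$ has the law of $\tilde\tau+\sum_l\xi_l\psi_l$ with $\tilde\tau$ random and independent of $\xi$. Discard the event $\max|\xi_l|>\Lambda$ and condition on $\tilde\tau$.
\end{proof}

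\begin{lem}\label{l:bump}
For each word $c$ of length $k$ there are real smooth functions $\psi_c^0$ and $\psi_c^1$ which equal $1$ and $x$ respectively on $I_c$, vanish on the other cells of length $k$, and satisfy $\|\psi_c^\bullet\|_{C^m}\le C^k$ and $\|\psi_c^\bullet\|_*\le\exp(Ck^{11/10})$.
\end{lem}

\begin{proof}
By \eqref{e:dist} and \eqref{e:gap} we can choose $\rho=C^{-k}$ much smaller than all gaps between cells of length $k$. Let $\kappa$ be an even smooth function supported in $[-1,1]$, of integral $1$, whose Fourier transform is $O(e^{-|\xi|^{1/2}})$. Restrict $1$ or $x$ to the $\rho$-neighborhood of $I_c$ and convolve with $\rho^{-1}\kappa(\cdot/\rho)$. The $j$-th coefficient of the result is $O(e^{-\frac12(\rho j)^{1/2}})$. Use \eqref{e:sigma}, and split the sum defining $\|\cdot\|_*$ at $j=\rho^{-2}$.
\end{proof}

If $k\le2\Lambda^{4/5}$, then $N^{k+1}\exp(Ck^{11/10})=\exp(O(\Lambda^{22/25}))$. So the functions $\varsigma\psi_c^0,\varsigma\psi_c^1$, $|c|=k$, form an admissible family. It stays admissible if we add sums of the $\varsigma\psi_c^0$ over disjoint sets of words. On the other hand $\nu\varsigma=\nu^{1-o(1)}$, so these perturbations change the phases by large amounts.

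\section{Proof of the upper bounds in Theorems \ref{t:gap} and \ref{t:weyl}}\label{s:upper}

In this section $T$ is a large integer and $\nu\in[T,T+1]$. We use $T$ in place of $\nu$ in the norm $\|\cdot\|_m$ and in the definitions of Section \ref{s:gauss}.

\begin{prop}\label{p:upper}
Let $\gamma_0\le\gc$ and $d>d(\gamma_0)$, and let $m$ be large enough. With high probability, for all $\nu\in[T,T+1]$ and all $n$, the operator $\cL^n$ is the sum of an operator of norm at most $T^Ce^{\gamma_0n}$ and an operator of rank at most $(n+1)T^d$. If $\gamma_0>\gc$, the same holds without the second operator.
\end{prop}

This implies the upper bounds. Let $\gamma>\gamma_0$, take $n=\lceil\Lambda^2\rceil$, and apply Lemma \ref{l:weyl} to $\cL^n$, whose norm is at most $C^n$. We get $\cN(\nu,\gamma)\le C\Lambda^2T^d$ in the first case and $\cN(\nu,\gamma)=0$ in the second. Let $\gamma_0$ and $d$ run over countable dense sets and use the continuity of $d(\cdot)$. Almost surely,
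\begin{equation}\label{e:upper}
\limsup_{\nu\to\infty}\log r_s(\nu)\le\gc,\qquad\limsup_{\nu\to\infty}\frac{\log\cN(\nu,\gamma)}{\log\nu}\le d(\gamma)\quad\text{for all }\gamma\le\gc.
\end{equation}

\subsection{Heavy and light words}

Put $R=e^{-\gamma_0}$ and $b_u=R^{2|u|}a_u^2$. For a small $\eta>0$, let $\cU$ be the set of words $u$ with $\rho_u\le T^{-1-\eta}$ such that no shorter prefix of $u$ has this property. Partitions of this kind were used for transfer operators in \cite{DZ}. For $u\in\cU$ we have $\rho_u\asymp T^{-1-\eta}$ and $|u|\asymp\Lambda$. Hence $\sum_{u\in\cU}R^{|u|}a_u\le T^{C_1}$.

\begin{lem}\label{l:heavy}
For $\eta$ small, $\cU$ splits into ``heavy'' and ``light'' words in such a way that there are $o(T^d)$ heavy words, none if $\gamma_0>\gc$, and $\sum_{u\ \mathrm{light}}b_u\le T^{-c_0}$. Here $c_0>0$ depends neither on $m$ nor on $B$.
\end{lem}

\begin{proof}
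If $\gamma_0>\gc$, then $\Pr(2(W-\gamma_0))<0$. So $\sum_{|u|=n}b_u$ decays exponentially, and we call all words light.

Otherwise choose $d'>d(\gamma_0)$ and $\eta$ such that $d'':=(1+\eta)d'+\eta<d$. For $s\in[0,1]$ let
\[
\Psi(s,\mu)=h(\mu)+2s(\mu(W)-\gamma_0)-(1-s)d'\mu(J).
\]
If $\gamma(\mu)<\gamma_0$, then $\Psi(1,\mu)<0$. If $\gamma(\mu)\ge\gamma_0$, then $\dim\mu<d'$ and $\Psi(0,\mu)<0$. By compactness, $\max_\mu\min_s\Psi<0$. The function $\Psi$ is affine in each variable, continuous in $s$ and upper semicontinuous in $\mu$. The minimax theorem therefore gives $s$ with $\Pr(2s(W-\gamma_0)-(1-s)d'J)<0$, and by continuity we may take $0<s<1$. Then $\sum_ub_u^s\rho_u^{(1-s)d'}<\infty$, so
\[
\sum_{u\in\cU}b_u^s\le CT^{(1-s)(1+\eta)d'}.
\]
Call $u$ heavy if $b_u\ge T^{-d''}$. There are at most $T^{sd''}\sum b_u^s\le CT^{d''}$ heavy words. The sum of $b_u$ over the light words is at most $T^{-(1-s)d''}\sum b_u^s\le CT^{-(1-s)\eta}$.
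\end{proof}

\subsection{Square root cancellation}

Let $\cT_1(z)=\sum_{u\ \mathrm{light}}z^{|u|}\cL_u$. Fix $p\ge2$ with $c_0(p-1)/2\ge C_1+3$. Note that $p$ does not depend on $m$.

\begin{lem}\label{l:sqrt}
If $m$ is large, then with high probability $\|\cT_1(z)^p\|\le1/2$ for all $|z|\le R$ and all $\nu\in[T,T+1]$.
\end{lem}

\begin{proof}
We have $\cT_1^p=\sum z^{|uw|}\cL_{uw}$, where $u$ is light and $w$ is a concatenation of $p-1$ light words. Since $\rho_{uw}\le CT^{-p}$, Lemma \ref{l:branch} shows that the $\cR_{uw}$ contribute at most $CT^{1/2+pC_1-(p-1)(m-1/2)}$. This tends to $0$ if $m$ is large.

For the $\cA_{uw}$ we apply Lemma \ref{l:split} to the family $\varsigma\psi_c^0$, $|c|=k:=\lceil\Lambda^{4/5}\rceil$. Fix $u$ and $n=|w|=O(\Lambda)$. Let $\mathbf n_c(w)$ be the number of occurrences of $c$ in $uw$ which end after the end of $u$. Since $|u|\ge k$,
\[
\sum_w\cA_{uw}=M_uZ(\nu),\qquad Z(\nu)=\sum_we^{i\nu\varsigma\langle\xi,\mathbf n(w)\rangle}\tilde\cA_{uw}(\nu).
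\]
Here $\tilde\cA_{uw}$ is built with the roof function $\tilde\tau$, and $M_u$ is the multiplication by $\exp(i\nu(\tau_\xi-\tilde\tau)_u)$. On the range of $Z$ it has norm at most $C$ when $\max|\xi_c|\le\Lambda$.

The vector $\mathbf n(w)$ almost determines $w$. Indeed, $w$ is covered by the subwords of $uw$ of length $k$ which end at the positions $n,n-k,\dots$ of $w$. Each of them is one of the at most $n$ words in the support of $\mathbf n(w)$. So at most $n^{n/k+1}=T^{o(1)}$ words $w'$ have $\mathbf n(w')=\mathbf n(w)$. For the other $T^{O(1)}$ words $w'$,
\[
\big|\E\,e^{i\nu\varsigma\langle\xi,\mathbf n(w)-\mathbf n(w')\rangle}\big|\le e^{-\nu^2\varsigma^2/2}\le e^{-T}.
\]
Therefore, for any deterministic Hilbert--Schmidt operators $Y_w$,
\begin{equation}\label{e:diag}
\E\Big\|\sum_we^{i\nu\varsigma\langle\xi,\mathbf n(w)\rangle}Y_w\Big\|_{\HS}^2\le T^{o(1)}\sum_w\|Y_w\|_{\HS}^2.
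\end{equation}

This applies to $Z$, and also to the sums over $w$ in
\[
\partial_\nu Z=\sum_we^{i\nu\varsigma\langle\xi,\mathbf n(w)\rangle}\,i\tilde\tau_{uw}\tilde\cA_{uw}+i\varsigma\sum_c\xi_c\sum_we^{i\nu\varsigma\langle\xi,\mathbf n(w)\rangle}\,\mathbf n_c(w)\tilde\cA_{uw}.
\]
We have $\|\tilde\tau_{uw}\|_{C^m}=O(\Lambda)$, $\mathbf n_c(w)=O(\Lambda)$ and $\varsigma N^{k+1}\le1$. We also have
\[
\sup_\nu\|Z\|_{\HS}\le\int_T^{T+1}\big(\|Z\|_{\HS}+\|\partial_\nu Z\|_{\HS}\big)\,d\nu .
\]
So \eqref{e:diag}, the Cauchy--Schwarz inequality and Lemmas \ref{l:branch} and \ref{l:heavy} give
\[
R^{|u|+n}\,\E\sup_\nu\|Z(\nu)\|_{\HS}\le T^{1/2+o(1)}\,b_u^{1/2}\,T^{-c_0(p-1)/2}.
\]
The sum over $u$ and $n$ is at most $T^{1+C_1-c_0(p-1)/2}\le T^{-2}$. Markov's inequality concludes the proof.
\end{proof}

\subsection{Proof of Proposition \ref{p:upper}}

Assume the conclusion of Lemma \ref{l:sqrt}, and let $|z|\le R$. By Lemma \ref{l:branch}, $\|\cT_1\|\le T^{C_1+1}$. Hence $\|(1-\cT_1)^{-1}\|\le T^{p(C_1+1)}$. Put
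\[
\cT_0=\cT_1+\sum_{u\ \mathrm{heavy}}z^{|u|}\cR_u,\qquad\cT=\cT_0+\sum_{u\ \mathrm{heavy}}z^{|u|}\cA_u=\sum_{u\in\cU}z^{|u|}\cL_u.
\]
We have $\|\cT_0-\cT_1\|\le CT^{C_1+1/2-\eta(m-1/2)}$. So for $m$ large, $(1-\cT_0)^{-1}$ is holomorphic on $|z|\le R$ and has norm at most $2T^{p(C_1+1)}$.

Let $H(z)=1+\sum z^{|v|}\cL_v$, the sum being over the words $v$ with no prefix in $\cU$. These have length $O(\Lambda)$, so $\|H(z)\|\le T^C$. Every word is, in a unique way, a concatenation of words of $\cU$ followed by at most one such $v$. Thus, as formal power series,
\[
\sum_nz^n\cL^n=(1-\cT)^{-1}H=(1-\cT_0)^{-1}H+\sum_{u\ \mathrm{heavy}}z^{|u|}(1-\cT)^{-1}\cA_u(1-\cT_0)^{-1}H.
\]
By Cauchy's estimate, the coefficient of $z^n$ in the first term on the right has norm at most $T^CR^{-n}$. For each heavy $u$, the coefficient of $z^n$ in the corresponding term is a sum of at most $n+1$ operators which factor through $\cA_u$. So it has rank at most $(n+1)m$. There are $o(T^d)$ heavy words, and the proposition follows.\qed

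\section{A resolvent bound: from singular values to resonances}\label{s:resolvent}

\begin{prop}\label{p:res}
Let $\gamma<\gamma'$ and let $m$ be large enough. With high probability,
\[
s_{\cN(\nu,\gamma)+1}(\cL^n)\le\exp(\Lambda^{8/7})\,e^{\gamma'n}\qquad\text{for all }n.
\]
\end{prop}

The idea is that a large resolvent makes a determinant very sensitive to some Fourier coefficient of $\tau$, and that this is unlikely.

\subsection{The determinant and its derivative}

Put $R=e^{-\gamma}$ and $\Omega=\{z:e^{-\gamma'}\le|z|\le R\}$. Choose $C_2$ with $\sum_{|u|=k}a_u\le e^{C_2k}$ for all $k$. Take $m$ so large that $8RC_0\theta^m\le1$ and $2Re^{C_2}\theta^{m-1/2}\le1$. For $|z|\le2R$ define
\begin{gather*}
G_0=(1-z\cL(1-\Pi))^{-1},\qquad G=(1-z\cL)^{-1},\qquad\Phi=G-G_0=zG\cL\Pi G_0,\\
\Delta(z;\tau)=\det\big(G_0(1-z\cL)\big)=\det(1-zG_0\cL\Pi).
\end{gather*}
By Lemma \ref{l:LY}, $\|G_0\|\le2$ and $|\Delta|\le e^{C\nu^2}$, also for complex $\tau$ with $|\mathrm{Im}\,\tau|\le1/\nu$. The function $\Delta$ is holomorphic in $z$ and $\tau$, it equals $1$ at $z=0$, and its zeros are the poles of $G$.

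The operator $\Phi$ has rank $O(\nu^2)$, and
\begin{equation}\label{e:Phi}
z\Phi\cL=\Phi-zG_0\cL\Pi,\qquad z\cL\Phi=\Phi-z\cL\Pi G_0.
\end{equation}
By iteration, $z^k\Phi\cL^k-\Phi$ and $z^k\cL^k\Phi-\Phi$ have trace norm at most $\nu^2C^k$.

The derivative of $\cL$ with respect to $\tau$ in the direction $\psi$ is $\dot\cL=i\nu\cL\psi$, where $\psi$ acts by multiplication. For $Y=G_0(1-z\cL)$ we compute
\[
\dot YY^{-1}=zG_0\dot\cL\big((1-\Pi)G_0-G\big)G_0^{-1}=-zG_0\dot\cL(\Phi+\Pi G_0)G_0^{-1}.
\]
Taking the trace and using \eqref{e:Phi}, we obtain
\begin{equation}\label{e:logder}
\partial_\psi\log\Delta=-i\nu\Tr(\Phi\psi)+O(\nu^3\|\psi\|_{C^m}).
\end{equation}

\begin{lem}\label{l:trace}
There is a constant $C_*$ such that, for every $z\in\Omega$ which is not a pole of $G$,
\[
\|G(z)\|\le\nu^C\Big(1+\max_{j\le\nu^{C_*}}|\partial_{e_j}\log\Delta(z;\tau)|\Big).
\]
\end{lem}

\begin{proof}
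\emph{Step 1: a smooth test vector.} From $\Phi=z(\Phi+G_0)\cL\Pi G_0$ we get $\|\Phi\|\le C+C\|\Phi\cL\Pi\|$. Expand $\Pi$ in the Fourier basis, and split each $\cL e^{ijx}$ according to the intervals $I_i$. We find a letter $i$ and a function $\beta=1_{I_i}\chi\tilde\beta$, with $\|\tilde\beta\|_{C^{m+1}(I_i)}\le\nu^C$, such that $\|\Phi\|\le\nu^C(1+\|\Phi\beta\|_m)$.

\emph{Step 2: a point of $K$.} Let $f=\Phi\beta$. By \eqref{e:Phi} and Lemma \ref{l:branch},
\[
\|f\|_m\le R^k\|\cL^kf\|_m+\nu^CC^k\le C^k\sup_K|f|+C\nu^m2^{-k}\|f\|_m+\nu^CC^k.
\]
Choose $k=O(\Lambda)$ with $C\nu^m2^{-k}\le1/2$. We obtain a point $x_*\in K$ and a constant $C_3$ with
\begin{equation}\label{e:point}
\|\Phi\|\le\nu^{C_3}\big(1+|(\Phi\beta)(x_*)|\big).
\end{equation}

\emph{Step 3: this value is almost a trace.} Since $A$ is primitive, for each large $k$ there is a word $c$ of length $k$, starting with $i$, whose cell lies within distance $C\theta^k$ of $x_*$. On $I_c$ define $\psi$ by $\psi\circ\phi_c=\tilde\beta/g_c$. By \eqref{e:dist} and \eqref{e:gap}, $\psi$ extends to a complex function on $\T$ which vanishes on the other cells of length $k$ and satisfies $\|\psi\|_{C^{m+1}}\le\nu^CC^k$. Then
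\[
\cL^k(\psi f)=\beta\cdot f\circ\phi_c\qquad\text{for all }f\in H^m.
\]
This operator differs from $f\mapsto f(x_*)\beta$ by an operator of norm at most $\nu^C\theta^{k/2}$, with $C$ independent of $k$. Since $\Phi$ has rank $O(\nu^2)$,
\[
|\Tr(\Phi\cL^k\psi)-(\Phi\beta)(x_*)|\le\nu^C\theta^{k/2}\|\Phi\|.
\]
Choose $k=O(\Lambda)$ so that the right side is at most $\frac12\nu^{-C_3}\|\Phi\|$. By \eqref{e:Phi}, $z^k\Tr(\Phi\cL^k\psi)=\Tr(\Phi\psi)+O(\nu^C)$, and $|z|^{-k}\le\nu^C$ on $\Omega$. Thus \eqref{e:point} gives
\[
\|\Phi\|\le\nu^C\big(1+|\Tr(\Phi\psi)|\big),\qquad\|\psi\|_{C^{m+1}}\le\nu^C.
\]

\emph{Step 4: truncation.} The part of $\psi$ spanned by the $e_j$ with $j>\nu^{C_*}$ has $H^m$ norm at most $C\nu^{-C_*}\|\psi\|_{C^{m+1}}$. Since $H^m$ is an algebra, it contributes at most $\nu^{C-C_*}\|\Phi\|$ to the trace. For $C_*$ large this is absorbed in the left side. For the remaining coefficients of $\psi$ we use \eqref{e:logder}. Finally $\|G\|\le\|\Phi\|+2$.
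\end{proof}

\subsection{Proof of Proposition \ref{p:res}}

Let $\varsigma_1=\nu^{-2}\min_{j\le\nu^{C_*}}\sigma_j$. By \eqref{e:sigma}, $\varsigma_1\ge\exp(-C\Lambda^{11/10})$. Fix $j\le\nu^{C_*}$ and apply Lemma \ref{l:split} to the single function $\varsigma_1e_j$.

For fixed $\tilde\tau$ and $z$, the function $\zeta\mapsto\Delta(z;\tilde\tau+\zeta\varsigma_1e_j)$ is holomorphic and bounded by $e^{C\nu^2}$ on $|\zeta|\le4\Lambda$. Apply Lemma \ref{l:logder} with $M(z)=1+C\nu^2-\log|\Delta(z;\tilde\tau)|$. Since $\E|\xi-a|^{-1/2}\le C$ for every $a\in\mathbb C$, we get
\[
\E\Big[1_{|\xi|\le\Lambda}\,|\varsigma_1\partial_{e_j}\log\Delta(z;\tau_\xi)|^{1/2}\Big]\le CM(z).
\]
The mean of $\log|\Delta(\cdot\,;\tilde\tau)|$ on each circle centered at $0$ is nonnegative. So the integral of $M$ over $\Omega$, with respect to area, is $O(\nu^2)$. Markov's inequality, a union bound over $j$ and Lemma \ref{l:trace} now show that, with high probability,
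\begin{equation}\label{e:area}
\int_\Omega\|G(z)\|^{1/2}\le\exp(C\Lambda^{11/10}).
\end{equation}

By Jensen's formula $G$ has $O(\nu^2)$ poles in $\Omega$. So there is a circle $|z|=r$ whose $c\nu^{-2}$-neighborhood lies in $\Omega$ and contains no pole. The function $\|G\|^{1/2}$ is subharmonic there, and \eqref{e:area} gives $\|G\|\le\exp(\Lambda^{8/7})$ on this circle. Let $\Pi_r$ be the spectral projector of $\cL$ on $|\lambda|>1/r$. Its rank is at most $\cN(\nu,\gamma)$, and
\[
\cL^n(1-\Pi_r)=\frac1{2\pi i}\oint_{|z|=r}z^{-n-1}G(z)\,dz.
\]
Since $1/r\le e^{\gamma'}$, the proposition follows.\qed

\section{Proof of the lower bounds in Theorems \ref{t:gap} and \ref{t:weyl}}\label{s:lower}

\begin{prop}\label{p:sing}
Let $\mu$ be an invariant measure, $\gamma_1<\gamma(\mu)$, $0<d<\dim\mu$ and $m\ge2$. There is an integer $n=n(\nu)\asymp\Lambda^{6/5}$ such that, with high probability,
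\[
s_{\lceil\nu^d\rceil}(\cL^n)>e^{\gamma_1n}.
\]
\end{prop}

Let us first deduce the theorems. Let $\gamma<\gc$ and $0<d<d(\gamma)$. By continuity of $d(\cdot)$ there is $\mu$ with $\gamma(\mu)>\gamma$ and $\dim\mu>d$. Choose $\gamma<\gamma'<\gamma_1<\gamma(\mu)$. Since $6/5>8/7$, Propositions \ref{p:res} and \ref{p:sing} give, with high probability,
\[
s_{\cN(\nu,\gamma)+1}(\cL^n)<s_{\lceil\nu^d\rceil}(\cL^n).
\]
Hence $\cN(\nu,\gamma)\ge\nu^d$. Almost surely this holds for all rational $\gamma,d$ as above and all large $\nu\in2\pi\mathbb N$. Together with \eqref{e:upper}, the monotonicity of $\cN$ in $\gamma$ and the continuity and positivity of $d(\cdot)$, this proves Theorems \ref{t:gap} and \ref{t:weyl}.

It remains to prove Proposition \ref{p:sing}. Write $h=h(\mu)$, and fix $\epsilon>0$ with
\begin{equation}\label{e:eps}
\gamma_1+6\epsilon\le\gamma(\mu),\qquad\frac{h-\epsilon}{\mu(J)+3\epsilon}>d.
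\end{equation}
We use the parameters
\[
\ell=\lceil\Lambda^{4/5}\rceil,\quad t=\lceil\Lambda^{1/2}\rceil,\quad P=\lceil\Lambda^{2/5}\rceil,\quad L=\Big\lfloor\frac{\Lambda}{\ell(\mu(J)+3\epsilon)}\Big\rfloor,\quad Y=\lceil e^{t/2}\rceil,
\]
and $n=P\ell$. Note that $L\asymp\Lambda^{1/5}$, so $L\le P$.

\subsection{Symbolic dynamics: markers and blocks}

We use the marker method of symbolic dynamics. A \textbf{loop} is a word which begins and ends with the letter $1$. It factors uniquely into first return loops. Since $A$ is primitive and $N\ge2$, there are two different first return loops $\alpha$ and $\beta$. A \textbf{marker} is a loop
\[
\alpha^3\beta\,v_1\cdots v_t\,\beta,\qquad v_j\in\{\alpha\beta,\beta\alpha\}.
\]
There are $2^t$ markers, all of the same length $t'=O(t)$.

Two occurrences of markers in a word never overlap, except possibly in an endpoint. Indeed, an overlap would be a loop which is a proper suffix of one marker and a prefix of another. It would end with $\beta$, hence begin with $\alpha^3$. But $\alpha^3$ occurs in a marker only at its beginning.

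\begin{lem}\label{l:bodies}
For large $\nu$ there are distinct markers $\omega_{l,p}$ $(1\le l\le Y$, $0\le p\le L+P)$ and a set $\cB$ of $Q\ge e^{\ell(h-\epsilon)}$ loops of length $\ell-t'$ with the following properties. No $b\in\cB$ contains any $\omega_{l,p}$, and for all $b,b'\in\cB$,
\[
\rho_b\ge e^{-\ell(\mu(J)+\epsilon)},\qquad a_b\ge e^{\ell(\mu(W)-\epsilon)},\qquad a_b\le3a_{b'}.
\]
\end{lem}

\begin{proof}
There are at least $e^{\ell(h-\epsilon/2)}$ loops of length $\ell-t'$ which satisfy the first two inequalities. For ergodic $\mu$ this follows from the theorems of Birkhoff and Shannon--McMillan--Breiman, together with the primitivity of $A$. In general, approximate $h(\mu),\mu(J),\mu(W)$ by a finite convex combination of ergodic components, and concatenate loops of proportional lengths.

The integer part of $\log a_b$ takes $O(\ell)$ values, and we keep the most frequent one. Each remaining loop contains at most $\ell$ markers. Choose as $\omega_{l,p}$ the $Y(L+P+1)$ markers contained in the fewest of these loops. Discarding the loops which contain one of them removes a proportion at most $\ell Y(L+P+1)2^{-t}=o(1)$.
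\end{proof}

The \textbf{blocks} of the family $l$ are the words
\[
c_{l,p}(b)=\omega_{l,p-1}\,b\,\omega_{l,p},\qquad1\le p\le L+P,\quad b\in\cB.
\]
They have length $k=\ell+t'$. A block contains the chosen markers only at its two ends, and each block begins with a chosen marker. This gives the following property.
\begin{quote}
$(\ast)$ Two occurrences of blocks in a word end at least $\ell$ steps apart. If they end exactly $\ell$ steps apart, they are $c_{l,p}(b)$ and $c_{l,p+1}(b')$ for some $l,p,b,b'$.
\end{quote}

Fix $y\in K\cap I_1$. For a family $l$ and $\bb=(b_1,\dots,b_{L+P})\in\cB^{L+P}$, put
\[
x_p(\bb)=\phi_{\omega_{l,0}b_1\omega_{l,1}\cdots b_p\omega_{l,p}}(y).
\]
Suppose that $p\ge L$ and that $\bb,\bb'$ differ at some position in $(p-L,p]$. Then $x_p(\bb)$ and $x_p(\bb')$ lie in different cells of length $L\ell$. By \eqref{e:dist} and Lemma \ref{l:bodies} these cells have diameter at least $e^{-L\ell(\mu(J)+2\epsilon)}$. So \eqref{e:gap} and the choice of $L$ give, for some $c_1\in(0,1)$,
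\begin{equation}\label{e:sep}
|x_p(\bb)-x_p(\bb')|\ge\nu^{-1+c_1}.
\end{equation}

\subsection{Test matrices and their leading coefficients}

By Lemma \ref{l:split} it is enough to treat the roof function
\[
\tau_\xi=\tilde\tau+\varsigma\sum_{c\text{ block}}(\xi_c\psi_c^0+\xi_c'\psi_c^1)+\varsigma\sum_{l=1}^Y\xi_l''\sum_{c\text{ in family }l}\psi_c^0,
\]
where $\tilde\tau$ is fixed and all the variables $\xi,\xi',\xi''$ are independent standard Gaussians. Put $\zeta_l=\exp(i\nu\varsigma\xi_l'')$.

Fix a family $l$. For $\bu,\bv\in\cB^L$, let $x_\bu$ be the point $x_L(\bb)$ of any $\bb$ beginning with $\bu$. Let $f_\bv$ be the function $\psi^0$ of Lemma \ref{l:bump} for the word $v_1\omega_{l,P+1}\cdots v_L\omega_{l,P+L}$. Define the $Q^L\times Q^L$ matrix
\[
M^l_{\bu\bv}=(\cL^nf_\bv)(x_\bu)=\sum_{|w|=n,\ w_0=1}g_w(x_\bu)f_\bv(\phi_w(x_\bu)).
\]
Since $L\ell=O(\Lambda)$, we have $Q^L\le\nu^C$ and $\|f_\bv\|_m\le\nu^C$. Hence
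\begin{equation}\label{e:compress}
s_j(M^l)\le\nu^Cs_j(\cL^n)\qquad\text{for all }j.
\end{equation}

Consider the word $\omega_{l,0}u_1\cdots u_L\omega_{l,L}\,w$, and number the positions so that $w$ starts at $0$. The perturbation $\tau_\xi-\tilde\tau$ contributes to $g_w(x_\bu)$ only at the positions in $(0,n]$ where a block ends. Each such block gives one factor $\zeta_{l'}$, where $l'$ is its family. The block $c_{l,L}(u_L)$ ends at $0$. By $(\ast)$, at most $P$ blocks end in $(0,n]$, with equality exactly when $w=b_{L+1}\omega_{l,L+1}\cdots b_{L+P}\omega_{l,L+P}$ with all $b_p\in\cB$. So $M^l$ is a polynomial in $\zeta_1,\dots,\zeta_Y$ of the form
\begin{equation}\label{e:top}
M^l=\zeta_l^P\,\Theta^l+(\text{terms of total degree less than }P),
\end{equation}
where
\[
\Theta^l_{\bu\bv}=\sum_\bb g(\bb)\exp\Big(i\nu\varsigma\sum_{p=L+1}^{L+P}\big(\xi_{c_{l,p}(b_p)}+\xi'_{c_{l,p}(b_p)}\,x_p(\bb)\big)\Big).
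\]
The sum is over the $\bb\in\cB^{L+P}$ which begin with $\bu$ and end with $\bv$. The coefficient $g(\bb)$ is $g_w(x_\bu)$ computed with $\tilde\tau$, so it is deterministic. By Lemma \ref{l:bodies} there is a number $a_*$, depending on $l$, with
\[
C^{-P}a_*\le|g(\bb)|\le C^Pa_*,\qquad a_*\ge e^{n(\mu(W)-2\epsilon)}.
\]
Different families involve different variables. So the matrices $\Theta^l$ are independent of each other and of the $\zeta_l$.

\subsection{The fourth moment}

\begin{lem}\label{l:fourth}
There is a deterministic integer $j_1\ge\Lambda\lceil\nu^d\rceil$ such that, for each $l$, with probability at least $C^{-P}$, some $j_1\times j_1$ minor of $\Theta^l$ has modulus at least $\exp\big(nj_1(\gamma(\mu)-4\epsilon)\big)$.
\end{lem}

\begin{proof}
Let $\Theta=\Theta^l/a_*$, $S_1=\Tr(\Theta\Theta^*)$ and $S_2=\Tr((\Theta\Theta^*)^2)$. We expand $\E S_1$ as a sum over pairs of sequences $\bb$. We expand $\E S_1^2$ and $\E S_2$ as sums over quadruples $\bb^1,\dots,\bb^4$, where $\bb^2$ and $\bb^4$ come from the conjugated factors. There are $e^{O(n)}$ terms. Consider a term in whose phase some $\xi_c$ or $\xi'_c$ has a coefficient of modulus at least $\nu\varsigma\cdot\nu^{-1+c_1}$. Its expectation is at most $C^P\exp(-\nu^{c_1})$ in modulus, so all such terms together contribute $o(1)$. We call the other terms relevant.

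In $\E S_1$ the two sequences have the same first $L$ entries, so only the diagonal terms are relevant. Hence
\[
\E S_1\ge C^{-P}Q^{L+P}.
\]

For a quadruple, say that the position $p$ has
\begin{itemize}
\item type 0 if $b_p^1=b_p^2=b_p^3=b_p^4$,
\item type I if $b_p^1=b_p^2\ne b_p^3=b_p^4$,
\item type II if $b_p^1=b_p^4\ne b_p^2=b_p^3$.
\end{itemize}
In a relevant quadruple every position has one of these types. For $p>L$ this is forced by the variables $\xi_c$, and for $p\le L$ by the row indices. So there are at most $3^{L+P}Q^{2(L+P)}$ relevant quadruples, and
\[
\E S_1^2\le C^PQ^{2(L+P)}.
\]

Now write $S_2=\sum\Theta_{\bu\bv}\overline{\Theta_{\bu'\bv}}\,\Theta_{\bu'\bv'}\overline{\Theta_{\bu\bv'}}$. Here the first $L$ positions have type II or 0, and the last $L$ have type I or 0. We claim that a relevant quadruple has at least $L-1$ positions of type 0. This is clear if no position has type I. Otherwise let $p$ be the first position of type I, so that $p>L$. The coefficient of $\xi'_{c_{l,p}(b_p^1)}$ in the phase is $\nu\varsigma(x_p(\bb^1)-x_p(\bb^2))$. By \eqref{e:sep}, $\bb^1$ and $\bb^2$ agree on $(p-L,p]$. So the $L-1$ positions before $p$ do not have type II. They do not have type I either, and the claim follows. A position of type 0 offers $Q$ choices instead of $Q^2$, hence
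\[
\E S_2\le C^PQ^{2(L+P)-(L-1)}.
\]

By the Paley--Zygmund inequality, $S_1\ge\frac12\E S_1$ with probability at least $C^{-P}$. Apply Markov's inequality to $S_2$ and enlarge $C$. With probability at least $C^{-P}$ we then have both
\[
S_1\ge C^{-P}Q^{L+P}\qquad\text{and}\qquad S_2\le C^PQ^{2(L+P)-(L-1)}.
\]
The squared singular values of $\Theta$ which exceed $S_1/(2Q^L)$ have sum at least $S_1/2$. By the Cauchy--Schwarz inequality there are at least $S_1^2/(4S_2)$ of them. So, with $j_1=\lceil C^{-P}Q^{L-1}\rceil$ and a larger $C$,
\[
s_{j_1}(\Theta^l)\ge C^{-P}Q^{P/2}a_*\ge e^{n(\gamma(\mu)-3\epsilon)}.
\]
We have $j_1\ge\nu^{(h-\epsilon)/(\mu(J)+3\epsilon)-o(1)}$, which exceeds $\Lambda\lceil\nu^d\rceil$ by \eqref{e:eps}.

Finally, the $j_1$-th exterior power of $\Theta^l$ has norm at least $s_{j_1}(\Theta^l)^{j_1}$. Its entries are the minors, and its size is at most $Q^{Lj_1}\le\nu^{Cj_1}=e^{o(nj_1)}$. This gives the required minor.
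\end{proof}

\subsection{Proof of Proposition \ref{p:sing}}

Call a family good if the conclusion of Lemma \ref{l:fourth} holds for it. Split the $Y$ families into $P$ groups of nearly equal size. By independence, each group contains a good family, except with probability $P\exp(-C^{-P}\lfloor Y/P\rfloor)=O(\nu^{-2})$. We used here that $P=o(t)$.

Condition on the variables $\xi_c,\xi_c'$, and select $P$ good families. Condition also on the $\xi_l''$ of all other families. For each selected $l$, let $F_l$ be the minor of $M^l$ which corresponds to the large minor of $\Theta^l$, divided by that large minor. By \eqref{e:top}, $F_l$ is a polynomial in the $P$ remaining variables $\zeta$, and
\[
F_l=\zeta_l^{Pj_1}+(\text{terms of total degree less than }Pj_1).
\]

Let $j_0=\lceil\nu^d\rceil$. Suppose that $s_{j_0}(\cL^n)\le e^{\gamma_1n}$ and that all the Gaussian variables are at most $\Lambda$ in modulus, so that $\|\cL^n\|\le C^n$. We have $j_0\le j_1/\Lambda$. By \eqref{e:compress}, every $j_1\times j_1$ minor of $M^l$ is at most
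\[
\prod_{j\le j_1}s_j(M^l)\le\nu^{Cj_1}\,C^{nj_0}\,e^{\gamma_1n(j_1-j_0)}\le e^{nj_1(\gamma_1+\epsilon)}.
\]
By \eqref{e:eps}, it follows that $|F_l|\le e^{-\epsilon nj_1}=(e^{-\epsilon\ell})^{Pj_1}$ for every selected $l$.

The $\zeta_l$ are independent. Since $\nu\varsigma\to\infty$, each has density at most $2$ with respect to the Haar measure of the unit circle. By Lemma \ref{l:poly}, the event above has conditional probability at most
\[
2^P(Ce^{-\epsilon\ell})^{P/2}\le e^{-\epsilon n/3}=O(\nu^{-2}).
\]
This proves Proposition \ref{p:sing}, and completes the proof of Theorems \ref{t:gap} and \ref{t:weyl}.\qed

\appendix

\section{General lemmas on singular values and holomorphic functions}

\begin{lem}\label{l:weyl}
Let $S$ be an operator on a Hilbert space with $\|S\|\le M$ and $s_{j_0+1}(S)\le r'$, where $0<r'<r\le M$. Then $S$ has at most $j_0\log(M/r')/\log(r/r')$ eigenvalues of modulus at least $r$, counted with algebraic multiplicity.
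\end{lem}

\begin{proof}
Suppose that there are $j>j_0$ such eigenvalues, and restrict $S$ to a corresponding invariant subspace of dimension $j$. The modulus of the determinant of the restriction is the product of its singular values. Hence $r^j\le M^{j_0}(r')^{j-j_0}$.
\end{proof}

\begin{lem}[{\cite[\S3.9]{Ti}}]\label{l:logder}
Let $f$ be holomorphic on $|\zeta|\le r$, with $f(0)\ne0$ and $|f|\le e^M|f(0)|$, where $M\ge1$. Then $f$ has at most $M/\log2$ zeros $a$ in $|\zeta|\le r/2$, and
\[
\Big|\frac{f'(\zeta)}{f(\zeta)}-\sum_a\frac1{\zeta-a}\Big|\le\frac{CM}r\qquad\text{for }|\zeta|\le r/4,
\]
with an absolute constant $C$.
\end{lem}

\section{Simultaneous small values of polynomials}

For one variable the next lemma is a form of the classical estimates of Cartan and P\'olya; see \cite{BJZ} for related inequalities in several variables. What matters here is that the exponent grows with the number of variables. The proof compares two estimates of a Gram determinant, as in Zakharyuta's theory of the transfinite diameter \cite{Za}.

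\begin{lem}\label{l:poly}
Let $F_1,\dots,F_q$ be polynomials on $\mathbb C^q$ such that $F_l-\zeta_l^k$ has total degree less than $k$, and let $0<r\le1$. The set
\[
E=\{\zeta:\ |\zeta_l|=1\text{ and }|F_l(\zeta)|\le r^k\text{ for all }l\}
\]
has normalized Haar measure $|E|\le(Cr)^{q/2}$, with an absolute constant $C$.
\end{lem}

\begin{proof}
Assume $|E|>0$, and let $\pi_E$ be the normalized restriction of Haar measure to $E$. Let $\Gamma_D$ be the Gram determinant in $L^2(\pi_E)$ of the monomials $\zeta^\alpha$ with $|\alpha|\le D$.

\emph{Upper bound.} Write $\alpha_l=kk_l+k_l'$ with $0\le k_l'<k$. The polynomial $\prod_lF_l^{k_l}\zeta_l^{k_l'}$ is $\zeta^\alpha$ plus terms of lower total degree, and it is bounded by $r^{|\alpha|-qk}$ on $E$. Replacing the monomials by these polynomials is a unipotent change of basis. So Hadamard's inequality gives
\begin{equation}\label{e:gramup}
\tfrac12\log\Gamma_D\le\sum_{|\alpha|\le D}(|\alpha|-qk)\log r.
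\end{equation}

\emph{Lower bound.} Let $\varrho$ be a probability density on the unit circle and let $a\in\mathbb C$. Apply the inequality $\int\varphi\varrho\le\int\varrho\log\varrho+\log\int e^\varphi$ to $\varphi=-\frac12\log|\zeta-a|$. It gives, with an absolute constant $C'$,
\begin{equation}\label{e:entropy}
\int\log|\zeta-a|\,\varrho\ge-2\int\varrho\log\varrho-C'.
\end{equation}
Let $H_l$ be the mean of $\int\varrho\log\varrho$, where $\varrho$ is the conditional density of $\zeta_l$ given $\zeta_1,\dots,\zeta_{l-1}$ under $\pi_E$. By the chain rule, $\sum_lH_l=\log(1/|E|)$.

Order the monomials lexicographically, $\zeta_q$ being the most significant variable. Let $p$ be a polynomial with leading term $\zeta^\alpha$. As a polynomial in $\zeta_q$, it has degree $\alpha_q$ and a leading coefficient $p_1(\zeta_1,\dots,\zeta_{q-1})$ whose leading term is $\zeta_1^{\alpha_1}\cdots\zeta_{q-1}^{\alpha_{q-1}}$. Factor $p$ in $\zeta_q$ and apply \eqref{e:entropy} to each root. We get
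\[
\int\log|p|\,d\pi_E\ge\int\log|p_1|\,d\pi_E-\alpha_q(2H_q+C').
\]
By induction and Jensen's inequality, $\log\|p\|_{L^2(\pi_E)}\ge-\sum_l\alpha_l(2H_l+C')$.

The Gram--Schmidt process in this order writes $\Gamma_D$ as a product of squared norms of such polynomials, one for each $\alpha$. By symmetry $\sum_\alpha\alpha_l=\frac1q\sum_\alpha|\alpha|$. Hence
\[
\tfrac12\log\Gamma_D\ge-\Big(\frac2q\log\frac1{|E|}+C'\Big)\sum_{|\alpha|\le D}|\alpha|.
\]
Compare this with \eqref{e:gramup}, divide by $\sum|\alpha|$ and let $D\to\infty$. We obtain $\frac2q\log|E|\le\log r+C'$.
\end{proof}

\end{document}
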